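\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,mathrsfs}
\usepackage[colorlinks=true,linkcolor=blue]{hyperref}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\F}{\mathscr F}
\newcommand{\V}{\mathscr V}
\newcommand{\E}{\mathcal E}
\newcommand{\B}{\mathcal B}
\newcommand{\T}{\mathcal T}
\newcommand{\Hc}{\mathbb H}
\newcommand{\bS}{\mathbf S}
\newcommand{\1}{\mathbf 1}
\newcommand{\HS}{{\rm HS}}
\newcommand{\dG}{d\Gamma}
\newcommand{\ve}{\varepsilon}
\newcommand{\hw}{\widehat w}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\re}{Re}
\newtheorem{condition}{Condition}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{lemma}{Lemma}[section]
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]

\begin{document}
\title[First-order ferromagnetism in a dense Fermi gas]{A fluctuation-induced first-order ferromagnetic transition in a dense Fermi gas}
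\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider dense spin-$\frac12$ fermions at zero temperature, in two and three dimensions. They have a weak exchange interaction of fixed range, and a Curie--Weiss exchange which drives them ferromagnetic. We prove that the magnetization jumps in the thermodynamic limit, even when Stoner theory predicts a continuous onset. For this model, this establishes the first-order transition predicted by Belitz, Kirkpatrick and Vojta. The main ingredient is a two-sided random phase approximation for the energy in a Zeeman field, valid in infinite volume and for both signs of the coupling.
\end{abstract}

\tableofcontents

\section{Introduction}
\subsection{Introduction}
We study spin-$\frac12$ fermions at fixed chemical potential on the torus $\Lambda=(\R/L\mathbb Z)^d$, with $d\in\{2,3\}$ and volume $V=L^d$. The one-particle space is $\mathfrak h=L^2(\Lambda;\mathbb C^2)$. The kinetic energy and the density of states at the Fermi level are
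\[
h_0=k\,\ve(|p|/k),\qquad n=2(2\pi)^{-d}|\mathbb S^{d-1}|\,k^{d-1}.
\]
Here $\ve(1)=0$ and $\ve'(1)=1$, so that $k$ is the Fermi momentum. Let $\boldsymbol\sigma$ be the Pauli matrices, and put $\bS(f)=\dG(f\boldsymbol\sigma)$ and $\bS=\bS(1)$. On the fermionic Fock space we consider
\begin{equation}\label{model}
H=\dG(h_0)-\frac{\lambda}{2n}\int_\Lambda|\bS(w_x)|^2dx,\qquad H_J=H-\frac{J}{2nV}|\bS|^2,
\end{equation}
where $w_x=w(\cdot-x)$ and $J>0$. Up to a multiple of the particle number, the interaction in $H$ is the pair exchange $-\frac\lambda n\sum_{i<j}(w*w)(x_i-x_j)\,\boldsymbol\sigma_i\cdot\boldsymbol\sigma_j$. We first let $L\to\infty$, and then take $k$ large.

\medskip

Stoner theory \cite{Stoner} replaces the spin density by its mean. It leads to the minimization of $-P(\beta)+n\beta^2/(2(J+\lambda))$, where
\[
P(\beta)=\sum_\pm\int_{\R^d}(h_0\pm\beta)_-\frac{dp}{(2\pi)^d},\qquad P''(\beta)=\frac n2\big(\mathcal D(\beta/k)+\mathcal D(-\beta/k)\big),
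\]
and $\mathcal D(\ve(r))=r^{d-1}/\ve'(r)$. If $P''$ decreases strictly on $(0,\infty)$, the magnetization grows continuously from zero at $J+\lambda=1$. An example is $\ve(r)=\sinh((r^d-1)/d)$, for which $\mathcal D(s)=(1+s^2)^{-1/2}$ inside the band. Hertz's theory \cite{Hertz} of the quantum critical point also describes a continuous transition.

\medskip

Belitz, Kirkpatrick and Vojta \cite{BKV} predicted that this picture fails in clean metals. A magnetization $m$ gives an energy to the spin-flip particle-hole pairs of long wavelength. Their zero-point energy then contains a term $-|m|^3$ if $d=2$, and $m^4\log|m|$ if $d=3$. This term dominates any quartic one, and it makes the transition \emph{first order}. We refer to \cite{Brando} for the theory and the experiments, and to Maslov and Chubukov \cite{MC} for diagrammatic calculations, including a model with long-range exchange. These arguments are not rigorous, and their range of validity is still discussed \cite{BK,MLK}.

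\medskip

The goal of this article is to \textbf{prove that this mechanism operates in \eqref{model}}. For small $\lambda\neq0$ and large fixed $k$, we show that the magnetization is a discontinuous function of $J$. We know of no earlier proof of a first-order transition caused by this mechanism. The closest rigorous result is the Huang--Yang formula at arbitrary polarization \cite{GHNS}. In that dilute regime, the singular term would dominate the kinetic one only at exponentially small polarization, far below the error term.

\subsection{The random phase approximation}
The singular term is part of the correlation energy. On a fixed torus, and for repulsive spin-independent interactions, this energy was computed in \cite{HPR,BNPSS1,BNPSS2,BPSS,CHN}. Two recent works take the thermodynamic limit first. Benedikter, Lill, Porta and Schlein \cite{BLPS} prove the upper bound of the random phase approximation, for spinless fermions and $0\leq\widehat V\in C_c^\infty$. Chen, Ma and Zhao \cite{CMZ} obtain matching bounds for unpolarized Coulomb jellium.

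We need both bounds for a spin-dependent interaction around a polarized Fermi sea. Moreover, for $\lambda>0$ the interaction is attractive. Then no part of it can be dropped in a lower bound, and rare regions with many excitations could contribute as much energy as the rest of the system. Theorem \ref{thm2} provides these bounds.

\medskip

\noindent\textit{Organization of this article.} Section \ref{sec:main} contains the statements. Section \ref{sec:pre} introduces the pair operators, and Section \ref{sec:op} bounds them by the kinetic energy. We compute the correlation energy in Section \ref{sec:rpa}, and prove the main results in Section \ref{sec:proof}. The singular term is evaluated in Appendix \ref{app}.

\section{Main results}\label{sec:main}
\subsection{Statements}
\begin{condition}\label{cond}
The function $\ve$ is continuous on $[0,\infty)$ and smooth on $(0,\infty)$. It satisfies $\ve'>0$, $\ve(1)=0$, $\ve'(1)=1$, and $\ve(r)/r^d\to\infty$ as $r\to\infty$. Furthermore,
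\[
w(x)=V^{-1}\sum_{q\in(2\pi/L)\mathbb Z^d}\hw(q)e^{iq\cdot x},
\]
where $\hw\in C_c^\infty(\{|q|<1\})$ is real and radial, with $\hw(0)=1$ and $|\hw|\leq1$.
\end{condition}

The growth of $\ve$ prevents collapse at fixed chemical potential. The dispersion may be parabolic on any bounded interval.

Put $e_L(B)=V^{-1}\inf\sigma(H-BS^3)$. For small $|\lambda|$ and large $k$, these concave functions are locally bounded uniformly in $L$, see \eqref{stab}. We fix any sequence $L\to\infty$ along which they converge, and call the limit $e(B)$. Finally, let
\[
m_L(J)=V^{-1}\langle\Psi,|\bS|^2\Psi\rangle^{1/2},
\]
where $\Psi$ is any normalized ground state of $H_J$.

\begin{theorem}[First-order transition]\label{thm1}
Assume Condition \ref{cond}. There is $\lambda_0\in(0,\frac12]$ such that, for every $0<|\lambda|\leq\lambda_0$, there is $m_*>0$ with the following property. For every $\delta>0$ and every sufficiently large $k$, there is $J_*\in(0,2]$ such that
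\[
\limsup_{L\to\infty}m_L(J)\leq\delta n\quad\text{if }J<J_*,\qquad
\liminf_{L\to\infty}m_L(J)\geq m_*n\quad\text{if }J>J_*.
\]
\end{theorem}

The theorem follows from an expansion of $e(B)$. For a positive measure $\mu$ on $[-4,4]$ of mass at most one, and $|\lambda'|\leq\frac12$, put
\[
\mathcal F(\mu,\lambda')=\int_\R\log\Big|1-\lambda'\int\frac{\ell}{\ell-i\omega}\,d\mu(\ell)\Big|\frac{d\omega}{2\pi}.
\]
The integrand is $O((1+\omega^2)^{-1})$. Hence $\mathcal F$ is bounded, and continuous under weak convergence of $\mu$. Let $\mu_{q\kappa}$ be the law of $v\cdot q-2\kappa\beta$, with $v$ uniform on $\mathbb S^{d-1}$. With $\lambda_q=\lambda\hw(q)^2$, define
\begin{equation}\label{defF}
F(\beta)=\frac12\sum_{\kappa\in\{0,\pm1\}}\int_{|q|<1}\mathcal F(\mu_{q\kappa},\lambda_q)\frac{dq}{(2\pi)^d},\qquad|\beta|\leq1.
\end{equation}

\begin{theorem}[Energy in a field]\label{thm2}
Assume Condition \ref{cond} and $|\lambda|\leq\lambda_0$. Put $\beta=B/(1-\lambda)$, $u_2=0$ and $u_3=\mathcal D''(0)/(24\pi^2)$. As $k\to\infty$, uniformly in $|B|\leq\frac14$,
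\[
e(B)=-P(0)-\frac{nB^2}{2(1-\lambda)}-u_d\beta^4+F(\beta)+o(1).
\]
\end{theorem}

\begin{proposition}[The singular term]\label{prop}
For $|\lambda|\leq\lambda_0$ there is $c_2\in\R$ such that, as $\beta\to0$,
\[
F(\beta)-F(0)-c_2\beta^2=
\begin{cases}
-\dfrac{\lambda^2}{3\pi}|\beta|^3+o(|\beta|^3),&d=2,\\[2mm]
-c_4\,\beta^4\log\dfrac1{|\beta|}+O(\beta^4),&d=3.
\end{cases}
\]
Here $c_4=\lambda^2(1+O(\lambda))/(3\pi^2)$, and $c_4>0$ if $\lambda\neq0$.
\end{proposition}

\begin{remark}
The jump occurs at fixed $k$ and for either sign of $\lambda$. For $\lambda=0$ Stoner theory is exact, and in the example of the introduction there is no jump. The coefficient for $d=2$ agrees with the second- and third-order diagrams in \cite{MC}.
\end{remark}

\begin{remark}
The Curie--Weiss term is essential to our proof. We do not treat the transition of $H$ alone near $\lambda=1$, where modulated phases may compete \cite{MC}. We also do not exclude a magnetization of size $o(n)$ below $J_*$, and we obtain no rate in $k$.
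\end{remark}

\subsection{Outline of the proof}
The argument has three parts.

\medskip\noindent(i) We pass to particles and holes relative to the Stoner Fermi sea. There is no spectral gap. We control the number of excitations by their energy and the density of states, using the inequality of C\'ardenas \cite{Cardenas}; related bounds on a fixed torus appear in \cite{HPR,BPSS}. We then bound the interaction by the kinetic energy, uniformly in the volume. This uses position-space estimates as in \cite{FGHP}, and a many-body form of Rumin's argument \cite{Rumin,FLLS}.

\medskip\noindent(ii) For the lower bound we complete a square in the fermionic kinetic energy, an idea of Christiansen, Hainzl and Nam \cite{CHN}; see also \cite{CMZ}. We do so only where the local number of excitations is much smaller than $n$. The main point is that the bounds of (i) remain true with the \emph{leftover square} in place of the kinetic energy, with constants independent of all cutoffs. This square pays for the attraction in the remaining regions. The upper bound uses a quasi-bosonic Bogoliubov state and local number operators, as in \cite{BNPSS1,BLPS}.

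\medskip\noindent(iii) By Proposition \ref{prop}, $e$ is not a convex function of $B^2$. The Curie--Weiss term turns this into a jump.

\subsection{Notations}
\begin{itemize}
\item $\int_q$ stands for $(2\pi)^{-d}\int dq$, and $O^\#$ for $O$ or $O^*$.
\item $\zeta$ is a smooth even function, nonincreasing on $[0,\infty)$, equal to $1$ on $[-1,1]$ and supported in $[-2,2]$.
\item $\varrho(z)=1+\sum_j(\frac L\pi\sin\frac{\pi z_j}L)^2$ and $g=\varrho^{-2d}$. A subscript $x$ denotes translation by $x$. We have $\varrho(z+z')\leq2\varrho(z)\varrho(z')$ and $|w|\leq Cg$.
\item Constants do not depend on $k$ or $L$.
\end{itemize}

\section{Preliminaries}\label{sec:pre}
In Sections \ref{sec:pre}--\ref{sec:rpa} we work along a sequence $k\to\infty$, $L\geq k^4$, $\beta_k\to\beta$, with $|\beta_k|\leq1$. The symbol $o(1)$ refers to this limit.

\subsection{Particles and holes}
Let $h=h_0-\beta_k\sigma^3$, $\mathsf P=\1(h<0)$ and $\mathsf Q=1-\mathsf P$. We label plane waves by $i=(p,\sigma)$, with energy $h_i$. By Condition \ref{cond},
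\begin{equation}\label{count}
V^{-1}\#\{i:|h_i|\leq E\}\leq CnE,\qquad E\geq k^{-3}/4.
\end{equation}
For bounded $E$, restricting $p/|p|$ to a cap of radius $\vartheta\geq k^{-1/2}$ gains a factor $\vartheta^{d-1}$.

Write the annihilation operators as $a_i=\alpha_i$ if $h_i\geq0$, and $a_i=\gamma_i^*$ if $h_i<0$. The Fermi sea becomes the vacuum $\Omega$. We adjoin the missing operators $\alpha_i,\gamma_i$, so that both are defined for every $i$. The resulting Fock space $\F$ contains the original one as the \emph{physical} subspace. The letter $c$ stands for $\alpha$ or $\gamma$. For an operator $A$ on $\mathfrak h$, put
\[
\dG_{\rm p}(A)=\sum A_{ij}\alpha_i^*\alpha_j,\quad \dG_{\rm h}(A)=\sum A_{ij}\gamma_j^*\gamma_i,\quad b^*(A)=\sum A_{ij}\alpha_i^*\gamma_j^*.
\]
Then $[\dG_{\rm p}(K),b^*(A)]=b^*(KA)$, $[\dG_{\rm h}(K),b^*(A)]=b^*(AK)$, and
\begin{equation}\label{comm}
[b(A),b^*(A')]=\Tr A^*A'-\dG_{\rm p}(A'A^*)-\dG_{\rm h}(A^*A').
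\end{equation}
In particular,
\begin{equation}\label{create}
\|b^*(A)\Phi\|_\F^2\leq\|b(A)\Phi\|_\F^2+\|A\|_\HS^2\|\Phi\|_\F^2.
\end{equation}
Inserting a basis between $T$ and $R$, and using $\|c^\#(u)\|\leq\|u\|$, we also get
\begin{equation}\label{CS}
\|b(TR)\Phi\|_\F,\ \|\dG_{\rm p}(RT^*)\Phi\|_\F\leq\|R\|_\HS\,\langle\Phi,\dG_{\rm p}(TT^*)\Phi\rangle^{1/2}.
\end{equation}
The same holds for holes, with the factors in the opposite order.

The kinetic energy and the local number of excitations are
\[
\Hc_0=\dG_{\rm p}(|h|)+\dG_{\rm h}(|h|),\qquad\nu_x=\dG_{\rm p}(g_x)+\dG_{\rm h}(g_x).
\]
The $\nu_x$ commute with each other, and $\nu_x\leq(2\varrho(x-y))^{2d}\nu_y$.

Let $\Sigma_0=\sigma^3$ and $\Sigma_{\pm1}=(\sigma^1\pm i\sigma^2)/\sqrt2$. On the physical subspace, define
\begin{gather*}
X_\kappa(x)=n^{-1/2}\big(\dG(w_x\Sigma_\kappa^*)-\Tr\mathsf Pw_x\Sigma_\kappa^*\big),\\
\Hc=\Hc_0-\frac\lambda2\sum_\kappa\int_\Lambda X_\kappa(x)^*X_\kappa(x)\,dx.
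\end{gather*}

\subsection{Pair operators}
A \emph{mode} is a smooth real function $f(q,s,s')$ on $\R^d\times[0,\infty)^2$, radial in $q$ and vanishing for $|q|\geq1$. It is \emph{regular} if it vanishes unless $s,s'\geq\eta$, for some $\eta>0$. Define $A_{\kappa f}(x)$ by the matrix elements
\[
n^{-1/2}V^{-1}e^{-iq\cdot x}f(q,h_i,-h_j)(\Sigma_\kappa)_{\sigma\sigma'}\1(h_i\geq0>h_j),
\]
where $i=(p,\sigma)$, $j=(p',\sigma')$ and $q=p-p'$. Put $b_{\kappa f}(x)=b(A_{\kappa f}(x))$; we often omit $\kappa$. Then
\begin{equation}\label{X}
X_\kappa=b_{\kappa\hw}+b^*_{-\kappa,\hw}+D_\kappa,
\end{equation}
where
\[
D_\kappa(x)=n^{-1/2}\big(\dG_{\rm p}(\mathsf Qw_x\Sigma_\kappa^*\mathsf Q)-\dG_{\rm h}(\mathsf Pw_x\Sigma_\kappa^*\mathsf P)\big).
\]
If $|q|\leq1$, $h_i$ is bounded and $(\Sigma_\kappa)_{\sigma\sigma'}\neq0$, then
\begin{equation}\label{lin}
h_i-h_j=\frac p{|p|}\cdot q-2\kappa\beta_k+O(|q|/k).
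\end{equation}
Thus only pair energies $\ell=s+s'\leq4$ occur. Computing the Riemann sums gives
\begin{equation}\label{trace}
\Tr A_{\kappa f}(x)^*A_{\kappa'f'}(y)=\frac{\delta_{\kappa\kappa'}}V\sum_{|q|<1}e^{iq\cdot(x-y)}\big((f,f')+o(1)\big),
\end{equation}
with an error uniform in $q$. Here
\[
(f,f')=\int_0^\infty d\mu_{q\kappa}(\ell)\int_0^\ell(ff')(q,s,\ell-s)\,ds
\]
is a function of $q$, which is smooth for regular modes. We also write $(f,f')_-=(f,f'/\ell)$, and denote the two norms by $|f|$ and $|f|_-$. Note that $|f|\leq2|f|_-$, and $|\1(\ell\in I)|_-^2=\mu_{q\kappa}(I)$ for $I\subset(0,\infty)$.

\begin{lemma}[Locality]\label{loc}
Let $f,f'$ be regular, $A=A_f(x)$, $A'=A_{f'}(y)$ and $M\in\mathbb N$.
\begin{enumerate}
\item[(a)] $\|\varrho_x^MA\varrho_x^M\|_\HS+n^{1/2}\|\varrho_x^MA\varrho_x^M\|\leq C$.
\item[(b)] For $r\in\{0,\frac12\}$ and every $K$,
\[
\|(\nu_x+1)^rb^\#(K)\Phi\|_\F\leq C\|\varrho_x^dK\|_\HS\|(\nu_x+1)^{r+1/2}\Phi\|_\F.
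\]
\item[(c)] The operators $\dG_{\rm p}(A'A^*)$ and $\dG_{\rm h}(A^*A')$, applied to $\Phi$, have norm at most $Cn^{-1/2}\varrho(x-y)^{-M}\|\nu_y^{1/2}\Phi\|_\F$.
\item[(d)] If $u$ is real and smooth, and $u'$ has compact support, then $u(h)g_xu(h)\leq Cg_x$.
\end{enumerate}
\end{lemma}

\begin{proof}
Take $x=0$. The matrix of $A$ is $n^{-1/2}V^{-1}$ times a function of $(p,p')$, supported in $|p-p'|\leq1$ and $|h_0(p)|\leq C$, whose derivatives are bounded uniformly in $k$. Multiplication by $\varrho$ acts as one minus the discrete Laplacian in momentum. Hence (a) follows from \eqref{count} and the Schur test. The discrete Leibniz rule shows likewise that $\varrho^du(h)\varrho^{-d}$ is bounded, which is (d).

For $r=0$, (b) follows from \eqref{CS} and \eqref{create}. For $r=\frac12$, use the case $r=0$ in
\[
\|(\nu+1)^{1/2}b^\#\Phi\|_\F^2=\langle(b^\#)^*b^\#\Phi,(\nu+1)\Phi\rangle\pm\langle b^\#\Phi,b^\#(gK+Kg)\Phi\rangle.
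\]
For (c), apply \eqref{CS} with $T=A\varrho_x^{M'}$ and $R=A'\varrho_x^{-M'}$, for large $M'$. By (a), $TT^*\leq Cn^{-1}g_x$ and $\|R\|_\HS\leq C\varrho(x-y)^{-M'}$. Holes are treated in the same way.
\end{proof}

We regard $x\mapsto O(x)\Psi$ as an element $O\Psi$ of $\V=L^2(\Lambda,dx/V;\F)$, whose norm is written $\|\cdot\|$. A real radial function $\phi(q)$ acts as a Fourier multiplier in $x$, and $\phi b_f^\#=b^\#_{\phi f}$. For a family $\xi=(\xi_i)$ of vectors in $\F$, indexed by all particle and hole labels, put
\[
\|\xi\|^2=V^{-1}\sum_i\|\xi_i\|_\F^2,\qquad\E[\xi]=V^{-1}\sum_i|h_i|\,\|\xi_i\|_\F^2.
\]
We write $\xi(z)$ for its position representation. If $\xi=c\Psi=(c_i\Psi)_i$, then $\E[\xi]=V^{-1}\langle\Psi,\Hc_0\Psi\rangle$.

\subsection{Finitely many modes}
Let $\mathsf L={\rm diag}(\ell_j)$ be invertible with $|\ell_j|\leq4$, and let $\mathsf v$ be a real vector with $|\mathsf v|\leq1$. Put $\mathsf M=1-\lambda_q\mathsf v\mathsf v^T$ and $\mathsf N=\mathsf M^{1/2}\mathsf L\mathsf M^{1/2}$. The identity $\Tr|\mathsf N|=\pi^{-1}\int_\R\log|\det(1+i\mathsf N/\omega)|\,d\omega$ and the formula for a rank-one determinant give
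\begin{equation}\label{det}
\tfrac12\big(\Tr|\mathsf N|-\Tr|\mathsf L|\big)=\mathcal F\Big(\sum_j\mathsf v_j^2\delta_{\ell_j},\lambda_q\Big).
\end{equation}

Suppose that, for each $\kappa$, we are given finitely many $\varphi_j\in C_c^\infty((0,\infty)^2)$, with disjoint supports and nonzero norms. We use two normalizations:
\begin{align}
e_j&=\varphi_j/|\varphi_j|_-,&\ell_j&=|e_j|^2,&\mathsf v_j&=(e_j,1)_-;\label{n1}\\
e_j&=\varphi_j/|\varphi_j|,&\ell_j&=(e_j,\ell e_j),&\mathsf v_j&=\ell_j^{-1/2}(e_j,1).\label{n2}
\end{align}
In either case, we form $\mathsf L_\kappa$ from the numbers $\ell_{\kappa j}$ and $-\ell_{-\kappa,j}$, and $\mathsf v_\kappa$ from the numbers $\mathsf v_{\kappa j}$ and $\mathsf v_{-\kappa,j}$.

\begin{lemma}\label{disc}
Let $\delta>0$. There is a finite union $U$ of disjoint open annuli, which omits a set of measure at most $\delta$ from the unit ball, with the following property. On the closure of each annulus there are functions $\varphi_{\kappa j}$ as above such that $|1-\sum_j\varphi_{\kappa j}|_-\leq\delta$. In both normalizations $|\mathsf v_\kappa|\leq1$, and \eqref{det} is within $\delta$ of $\mathcal F(\mu_{q\kappa},\lambda_q)$.
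\end{lemma}

\begin{proof}
Fix $q\neq0$, so that $\mu_{q\kappa}$ has no atoms. Cut $(0,4]$ into short intervals $I_j$, and discard those of measure zero. Let $\varphi_j$ approximate $\1(\ell\in I_j)$ in $|\cdot|_-$, with support in that strip. In both normalizations $\ell_j\in I_j$, and $\mathsf v_j^2\leq\mu_{q\kappa}(I_j)$ by Cauchy--Schwarz. As the construction is refined, $\sum\mathsf v_j^2\delta_{\ell_j}$ converges weakly to the part of $\mu_{q\kappa}$ on $(0,\infty)$. The part on $(-\infty,0)$ is the reflection of the positive part of $\mu_{q,-\kappa}$. This proves the claims at $q$, with strict inequalities in $\delta$. They persist for nearby $|q|$, and we conclude by compactness.
\end{proof}

\section{Operator estimates}\label{sec:op}
In this section $\Psi$ is a normalized physical state with finitely many particles. We write $\xi=c\Psi$ and $\E=\E[\xi]$.

\begin{lemma}[Number estimate]\label{num}
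We have $\|\nu^{1/2}\Psi\|^2\leq C\|\xi\|^2\leq C\sqrt n\,(\E+1)$. For regular $f$, we have $\|b_f^\#\Psi\|^2\leq C_f(\E+1)$.
\end{lemma}

\begin{proof}
As in \cite{Cardenas}, use $1\leq|h|/\eta+\1(|h|\leq\eta)$. The Pauli principle and \eqref{count} give $\|\xi\|^2\leq\E/\eta+Cn\eta$, and we take $\eta=n^{-1/2}$. For the second claim, use \eqref{CS} with $T=\1(|h|\geq\eta)g_x^{1/2}$ and fixed small $\eta$. Then average over $x$ and apply \eqref{create}.
\end{proof}

Each term of \eqref{X} is bilinear in the fermions. Let $s,s'$ be the values of $|h|$ on its two legs. Let $E$ run over the powers of $2$ in $[k^{-3},8]$, the smallest being $E_1$. Put $\zeta_E=\zeta(\cdot/E)$ and $\psi_E=\zeta_E-\zeta_{E/2}$. For $s,s'\leq4$,
\begin{equation}\label{dyadic}
1=\zeta_{E_1/2}(s)\zeta_{E_1/2}(s')+\sum_E\big(\psi_E(s)\zeta_E(s')+\zeta_{E/2}(s)\psi_E(s')\big).
\end{equation}
By \eqref{count}, the first term produces operators of norm $O(n^{1/2}k^{-3})=o(1)$. In the other terms we call the leg carrying $\psi_E$ the \emph{upper} leg.

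In $b_{\kappa\hw}\Psi$, anticommute the upper leg to the right and replace $c_i\Psi$ by $\xi_i$. This defines a linear map $\B_\kappa$ on \emph{arbitrary} families, and
\[
b_{\kappa\hw}\Psi=\B_\kappa\xi+o(1).
\]
For $0<\eta\leq\frac14$ put $u_\eta=(1-\zeta_\eta(s))(1-\zeta_\eta(s'))$. We define $\B^\eta$, $X^\eta$ and $D^\eta$ by inserting this factor.

\begin{lemma}[Pair terms]\label{pair}
\begin{enumerate}
\item[(a)] For every family $\xi'$, we have $\|\B_\kappa\xi'\|^2\leq C\E[\xi']$.
\item[(b)] If $\xi'$ is supported in $|h|\geq\eta_0$, then $\|(\B_\kappa-\B^\eta_\kappa)\xi'\|^2\leq C(\eta/\eta_0)\E[\xi']$.
\item[(c)] If $\E$ is bounded, and $\phi$ is smooth and vanishes near $q=0$, then
\[
\lim_{\eta\to0}\limsup_{k\to\infty}\|\phi(X_\kappa-X_\kappa^\eta)\Psi\|=0.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Consider the terms whose upper leg is an annihilation operator. Up to a bounded number of choices of spins and legs, they have the form
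\[
\sum_En^{-1/2}\int w(x-z)\,c^\#(u'_{E,z})\,\xi'_E(z)\,dz.
\]
Here $\xi'_E$ is obtained from $\xi'$ by a multiplier supported in $E/2\leq|h|\leq2E$. The vector $u'_{E,z}$ is obtained from $\delta_z$ by a multiplier supported in $|h|\leq8E'$. Both multipliers are bounded by one. In (a) we have $E'=E$. In (b) and (c) we have $E'=\min(E,\eta)$, because $1-u_\eta=\zeta_\eta(s)+(1-\zeta_\eta(s))\zeta_\eta(s')$.

Put $\vartheta=k^{-1/2}$. Divide the sphere into patches, with centers $v_a$, diameter $O(\vartheta)$ and area of order $\vartheta^{d-1}$. Split $\xi'_E=\sum_a\xi'_{E,a}$ according to $p/|p|$. Since $|q|\leq1$, the other leg can be restricted to a cap of radius $C\vartheta$ around $v_a$. Its squared norm is then at most $Cn\vartheta^{d-1}E'$. The corresponding term $G_{E,a}\in\V$ therefore satisfies
\[
\|G_{E,a}\|^2\leq C\vartheta^{d-1}E'\,\|\xi'_{E,a}\|^2.
\]
Let $N_E(q)$ be the number of $a$ for which the Fourier coefficient $\widehat G_{E,a}(q)$ is nonzero. Apply Cauchy--Schwarz at each $q$, with weights $\vartheta^{d-1}E'/E$. We obtain
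\[
\Big\|\phi\sum_{E,a}G_{E,a}\Big\|^2\leq C\,\E[\xi']\sup_q\phi(q)^2S(q),\qquad S(q)=\sum_E\frac{E'}E\,\vartheta^{d-1}N_E(q).
\]
Part (b) follows, since only $E\geq\eta_0/2$ occur there.

By \eqref{lin}, a nonzero coefficient requires $|\ell_a|\leq4E+C\vartheta|q|$, where $\ell_a=\pm v_a\cdot q\pm2\kappa\beta_k$ with signs fixed by the type of term. A slab of width $r$ meets the sphere in measure at most $C\sqrt r$. Hence
\begin{equation}\label{slab}
\vartheta^{d-1}N_E(q)\leq C(E/|q|+\vartheta)^{1/2}.
\end{equation}
In (a) the two energies add, so that also $|\ell_a|\geq E/2-C\vartheta|q|$. Thus each patch occurs for at most five values $E\geq4C\vartheta|q|$. By \eqref{slab}, the smaller values of $E$ contribute $O(\vartheta^{1/2}\log k)$. So $S\leq C$, which proves (a).

In (c), \eqref{slab} gives $S(q)\leq C(\eta/|q|)^{1/2}+o(1)$. It remains to treat the terms whose upper leg is a creation operator. We pass to their adjoints, at the cost of a commutator. For pair creation this cost is $O(\eta)+o(1)$, by \eqref{create} and \eqref{trace}. For a term $\dG_{\rm p}(K(x))$ it is at most $\langle\dG_{\rm p}(K^*K)\rangle$. The average of $K(x)^*K(x)$ over $x$ is diagonal in momentum, and bounded by $C/(nV)$. So the cost is $O(\|\xi\|^2/n)=o(1)$, and likewise for holes.
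\end{proof}

For a family $\tau$, write $\tau^{<E}=\zeta_E(|h|)\tau$ and $\tau^{>E}=\tau-\tau^{<E}$.

\begin{lemma}[Diagonal terms]\label{diag}
There are constants $C,C_1$ such that, for every family $\tau$,
\[
\|D_\kappa\Psi\|^2\leq\frac Cn\|\nu\Psi\|^2\leq C\Big(\E[\xi-\tau]+\frac{\|\xi\|^2}n+\int_0^\infty R_E(\tau)\,dE\Big),
\]
where
\[
R_E(\tau)=V^{-1}\iint g_x(z)\,\big\|\1(\nu_x\geq C_1nE)\,\tau^{>E}(z)\big\|_\F^2\,dz\,dx.
\]
\end{lemma}

\begin{proof}
The vector $D_\kappa(x)\Psi$ is the projection, onto the physical subspace, of $n^{-1/2}(\dG_{\rm p}-\dG_{\rm h})(w_x\Sigma_\kappa^*)\Psi$. In the position representation this operator is pointwise bounded by $Cn^{-1/2}\nu_x$. This gives the first inequality.

Fix $x$ and $E\geq k^{-3}$. Put $\Pi=\1(\nu_x\geq C_1nE)$ and $\|\xi\|_x^2=\int g_x(z)\|\xi(z)\|^2_\F\,dz$. The operator $c(z)$ lowers $\nu_x$ by $g_x(z)\leq1$, so
\[
\|\Pi\xi\|_x^2\geq\big\langle\nu_x\1(\nu_x\geq C_1nE+1)\big\rangle_\Psi.
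\]
Annihilation never raises $\nu_x$, so $\Pi c(u)=\Pi c(u)\Pi$ for every $u$. By \eqref{count}, it follows that $\|\Pi\xi^{<E}\|_x^2\leq C_0nE\langle\Pi\rangle_\Psi$. Therefore
\[
\big\langle\nu_x\1(\nu_x\geq C_1nE+1)\big\rangle_\Psi\leq2C_0nE\langle\Pi\rangle_\Psi+4\|(\xi-\tau)^{>E}\|_x^2+4\|\Pi\tau^{>E}\|_x^2.
\]
Integrate over $E\geq k^{-3}$. The left side gives at least $\langle\nu_x^2-2\nu_x\rangle/(C_1n)$. The first term on the right gives at most $C_0\langle\nu_x^2\rangle/(C_1^2n)$, which is absorbed if $C_1=2C_0$. Finally, average over $x$ and use $\int_0^\infty(1-\zeta_E(s))^2dE\leq s$.
\end{proof}

Taking $\tau=0$, and using \eqref{create} and Lemmas \ref{num} and \ref{pair}, we find $\sum_\kappa\|X_\kappa\Psi\|^2\leq C(\E+1)$. Comparison with $\Omega$ gives the following.

\begin{corollary}\label{apriori}
If $\lambda_0$ is small and $k$ is large, then $\Hc\geq\frac12\Hc_0-CV$ and $\inf\sigma(\Hc)\leq CV$. Ground states of $\Hc$ exist and satisfy $\E\leq C$.
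\end{corollary}

\section{The correlation energy}\label{sec:rpa}
\begin{theorem}\label{thm3}
If $|\lambda|\leq\lambda_0$, then $V^{-1}\inf\sigma(\Hc)\to F(\beta)$.
\end{theorem}

\subsection{Regions with few excitations}
Let $\Psi$ be a ground state with fixed particle number, and let $\xi=c\Psi$. Define
\[
t_x=\int\zeta(\nu_x/M)\,d\pi(M),
\]
where $\pi$ is the log-uniform probability measure on an interval
\[
[M_0,M_0e^{\sqrt{\log n}}]\subset[n^{2/3},n^{3/4}].
\]
Then $0\leq t\leq1$, and $\nu_x\leq2n^{3/4}$ on the range of $t_x$. We let $t$ act pointwise on $\V$.

\begin{lemma}\label{cut}
Given finitely many regular modes $e_j$, one can choose $M_0$ so that the following holds.
\begin{enumerate}
\item[(a)] $\|(1-t)\Psi\|\to0$, and $\|[t,b_f^\#]\Psi\|\to0$ for every mode $f$.
\item[(b)] For $\phi\in C_c^\infty$, we have $[t,\phi]\to0$ in operator norm on $\V$.
\item[(c)] For $\phi\in C_c^\infty$ and all $j$, we have $\|t(1-t)\phi b_{e_j}^\#\Psi\|\to0$.
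\item[(d)] If $O=b_f+b_{f'}^*$ with $f,f'$ regular, then
\[
\|tO^*\Psi\|^2-\|tO\Psi\|^2\to\int_q(|f|^2-|f'|^2).
\]
\item[(e)] For fixed $\eta$ and smooth $\phi$, we have $\|t\phi D^\eta_\kappa\Psi\|\to0$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) The first claim follows from Lemma \ref{num}. For the second, write $t=\int\widehat t(\theta)e^{i\theta\nu}d\theta$, where $\int|\theta\widehat t(\theta)|d\theta\leq Cn^{-2/3}$. Conjugation by $e^{i\theta\nu}$ replaces $A$ by $e^{\pm i\theta g}Ae^{\pm i\theta g}$, and $|e^{i\theta g}-1|\leq|\theta|g^{1/2}$. By \eqref{CS} and \eqref{create}, the commutator has norm at most $Cn^{-2/3}\|A\|_\HS\|(\nu+1)^{1/2}\Psi\|\leq Cn^{-5/12}$.

(b) As a function of $\nu$, the cutoff satisfies $|\nu t'(\nu)|\leq C/\sqrt{\log n}$. Hence $\|t_x-t_y\|\leq C\log(2\varrho(x-y))/\sqrt{\log n}$. The kernel of $\phi$ decays rapidly, so the claim follows.

(c) There are at least $c\sqrt{\log n}$ choices of $M_0$ for which the functions $t(1-t)$ have disjoint supports. By Lemma \ref{num}, one of them gives $\sum_{j,\#}\|t(1-t)b^\#_{e_j}\Psi\|^2\leq C/\sqrt{\log n}$. Now use (b).

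(d) Move $t$ to the right by (a), and use \eqref{comm} and \eqref{trace}. By Lemma \ref{loc}(c), the error is $O(n^{-1/8})$.

(e) Absorb $\phi$ into $w$. The particle term is $n^{-1/2}\dG_{\rm p}(ug_x^{1/2}Kg_x^{1/2}u)$. Here $K$ is bounded, and $u=u(h)$ is as in Lemma \ref{loc}(d) and vanishes for $|h|\leq\eta$. By Cauchy--Schwarz, its squared norm after multiplication by $t_x$ is at most
\[
Cn^{-1}\|t_x\dG_{\rm p}(ug_xu)t_x\|\,\langle\dG_{\rm p}(ug_xu)\rangle_\Psi.
\]
The average over $x$ is $O(n^{-1/4}\E/\eta)$. Holes are treated in the same way.
\end{proof}

For regular $f$ and $y\in\V$, define a family by
\[
(\T_fy)_i=\int_\Lambda[c_i,b_f^*(x)]\,y(x)\,dx.
\]
Write $\T_f=\T_f^{\rm p}+\T_f^{\rm h}$ for its particle and hole components. Then
\[
(\T_f^{\rm p})^*\xi=(\T_f^{\rm h})^*\xi=b_f\Psi,\qquad|h|\T_f=\T^{\rm p}_{sf}+\T^{\rm h}_{s'f}.
\]
In particular, $\T_f^*|h|\xi=b_{\ell f}\Psi$.

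\begin{lemma}\label{gram}
Let $f,f'$ be regular. In operator norm on $\V$,
\begin{align}
\T_{\kappa f}^*|h|\T_{\kappa'f'}\,t&=\delta_{\kappa\kappa'}(f,\ell f')\,t+o(1),\label{g1}\\
\B_\kappa\T_{\kappa'f'}\,t&=\delta_{\kappa\kappa'}(\hw,f')\,t+o(1).\label{g2}
\end{align}
If $y$ is bounded in $\V$, then $\int_0^\infty R_E(\T_fty)\,dE\to0$. Finally,
\begin{equation}\label{bessel}
\|tb^\#_f\Psi\|\leq C\sup_q|f|_-+o(1),
\end{equation}
with $C$ independent of $f$.
\end{lemma}

\begin{proof}
The operator $(\T_f^{\rm p})^*\T_{f'}^{\rm p}$ has the kernel
\[
\Tr A_f(x)^*A_{f'}(x')-\dG_{\rm h}\big(A_f(x)^*A_{f'}(x')\big).
\]
By \eqref{trace} and Lemma \ref{loc}(c), on the range of $t$ it equals the multiplier $(f,f')$ up to $o(1)$. The same holds for holes, and \eqref{g1} follows.

Next, $\B^\eta=(\T^{\rm p}_{f_1})^*+(\T^{\rm h}_{f_2})^*$, with regular modes satisfying $f_1+f_2=\hw u_\eta$. This gives \eqref{g2} for $\B^\eta$ and small $\eta$. Lemma \ref{pair}(b) allows us to let $\eta\to0$.

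Put $\tau=\T_fty$. The quantity $R_E(\tau)$ is bounded, and vanishes for $E\geq4$. So it suffices to show that it tends to zero for fixed $E>0$. The components of $\tau^{>E}$ are again of the form $\T^{\rm p}_{f'}ty$ and $\T^{\rm h}_{f'}ty$, with regular modes. They create one excitation on the range of $t_{x'}$. After this,
\[
\nu_x\leq1+2n^{3/4}(2\varrho(x-x'))^{2d}.
\]
Thus only points $x'$ with $\varrho(x-x')\geq r_k$ contribute, where $r_k\to\infty$. By Lemma \ref{loc}(a), the Hilbert--Schmidt norms of $g_x^{1/2}A_{f'}(x')$ and $A_{f'}(x')g_x^{1/2}$ are at most $C\varrho(x-x')^{-d}$. The inequalities of Minkowski and Young give
\[
R_E(\tau)^{1/2}\leq C\|y\|\int_{\varrho\geq r_k}\varrho^{-d}\to0.
\]

Finally, $\|tb_f\Psi\|^2=\langle\T_{f/\ell}\,t^2b_f\Psi,|h|\xi\rangle$. Cauchy--Schwarz and \eqref{g1} prove \eqref{bessel} for $b_f$. Lemma \ref{cut}(d) then gives it for $b_f^*$.
\end{proof}

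\subsection{Lower bound}
Fix $\delta\in(0,1)$, and apply Lemma \ref{disc} with the normalization \eqref{n1}. Choose a radial $\theta\in C_c^\infty(U;[0,\pi/2])$, equal to $\pi/2$ on the unit ball except for a set of measure $2\delta$. Put
\[
\phi=1-\cos\theta,\qquad\phi_1=\sin\theta,\qquad\text{so that}\quad2\phi-\phi^2=\phi_1^2.
\]
Multiply each $e_{\kappa j}$ by a radial cutoff in its annulus, equal to $1$ on the support of $\theta$ there. This makes it a regular mode. We keep its name, let $j$ run over all annuli, and write $b_{\kappa j}=b_{\kappa e_{\kappa j}}$. Choose $t$ by Lemma \ref{cut} for these modes. Below, $C$ does not depend on $\delta$.

\medskip\noindent\textit{Step 1: the kinetic energy.} Put
\[
\tau=\sum_{\kappa,j}\T_{\kappa,e_{\kappa j}/\ell}\;t\phi b_{\kappa j}\Psi,\qquad\widetilde\E=\E[\xi-\tau]\geq0.
\]
Then $\E=\widetilde\E+2\re\langle\tau,|h|\xi\rangle-\E[\tau]$. By \eqref{g1} and Lemma \ref{cut}(b),(c),
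\begin{align}
\E&=\widetilde\E+\sum_{\kappa,j}\big(2\re\langle t\phi b_{\kappa j}\Psi,b_{\kappa j}\Psi\rangle-\|t\phi b_{\kappa j}\Psi\|^2\big)+o(1)\notag\\
&=\widetilde\E+\sum_{\kappa,j}\|t\phi_1b_{\kappa j}\Psi\|^2+o(1).\label{s1}
\end{align}

\noindent\textit{Step 2: the interaction.} Let
\[
f_\kappa=\hw\sum_j\mathsf v_{\kappa j}e_{\kappa j},\qquad Y_\kappa=b_{\kappa f_\kappa}+b^*_{-\kappa,f_{-\kappa}}.
\]
We have $|f_\kappa|_-\leq1$. On the support of $\phi$, the mode $f_\kappa$ is an orthogonal projection of $\hw$, so $|\hw-f_\kappa|_-\leq\delta$ there. Write
\[
X_\kappa-Y_\kappa=(X_\kappa-X^\eta_\kappa)+D^\eta_\kappa+b_{\kappa,\hw u_\eta-f_\kappa}+b^*_{-\kappa,\hw u_\eta-f_{-\kappa}}.
\]
By Dini's theorem, $|\phi(1-u_\eta)|_-\to0$ uniformly in $q$ as $\eta\to0$. Apply Lemma \ref{pair}(c), Lemma \ref{cut}(e) and \eqref{bessel}, and let $\eta\to0$ after $k\to\infty$. We get
\[
\|t\phi(X_\kappa-Y_\kappa)\Psi\|\leq C\delta+o(1),\qquad\|tY_\kappa\Psi\|\leq C+o(1).
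\]
Lemma \ref{cut}(b),(c) then gives $\langle(X_\kappa-Y_\kappa)\Psi,t\phi Y_\kappa\Psi\rangle=O(\delta)+o(1)$. Expanding the square as in Step 1,
\begin{equation}\label{s2}
\|X_\kappa\Psi\|^2=\|(X_\kappa-t\phi Y_\kappa)\Psi\|^2+\|t\phi_1Y_\kappa\Psi\|^2+O(\delta)+o(1).
\end{equation}

\noindent\textit{Step 3: the remainder.} We claim that
\begin{equation}\label{s3}
\sum_\kappa\|(X_\kappa-t\phi Y_\kappa)\Psi\|^2\leq C_*\widetilde\E+C\delta+o(1),
\end{equation}
where $C_*$ depends only on $\ve$, $w$ and $d$. Lemmas \ref{num}, \ref{diag} and \ref{gram} give such a bound for $D_\kappa\Psi$.

For the annihilation part, drop $\kappa$ and put $Z=b_{\hw}-t\phi b_f$, with $f=f_\kappa$. By \eqref{g2} and Lemma \ref{cut}(b), $\B\tau=t\phi b_f\Psi+o(1)$. Hence $Z\Psi=\B(\xi-\tau)+o(1)$, and Lemma \ref{pair}(a) gives $\|Z\Psi\|^2\leq C\widetilde\E+o(1)$.

The creation part is $(1-t)b^*_{\hw}+tb^*_{\hw-\phi f}$. Move $t$ to the right by Lemma \ref{cut}(a), apply \eqref{create}, and move $t$ back. Since $\|(1-t)\Psi\|\to0$ and $\int_q|\hw-\phi f|^2\leq C\delta$, we find
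\begin{align*}
\|(1-t)b^*_{\hw}\Psi\|^2&\leq\|(1-t)b_{\hw}\Psi\|^2+o(1),\\
\|tb^*_{\hw-\phi f}\Psi\|^2&\leq\|tb_{\hw-\phi f}\Psi\|^2+C\delta+o(1).
\end{align*}
By Lemma \ref{cut}(c), the vectors on the right are $(1-t)Z\Psi+o(1)$ and $tZ\Psi+o(1)$. This proves \eqref{s3}.

\medskip\noindent\textit{Step 4: the bosonic square.} Fix $\kappa$. Let $\mathbf r$ be the vector with components $\phi_1b_{\kappa j}$ and $\phi_1b^*_{-\kappa,j}$, so that $\phi_1Y_\kappa=\hw\,\mathsf v_\kappa\cdot\mathbf r$. Let $\Pi_\pm$ be the positive and negative spectral projections of $\mathsf N_\kappa$. On each annulus, they and $\mathsf M_\kappa^{1/2}$ are smooth matrix multipliers, because $\mathsf N_\kappa$ is invertible.

Put $\mathbf z=\mathsf M_\kappa^{1/2}\mathbf r$, and take adjoints componentwise. Lemma \ref{cut}(b),(d) gives
\begin{align*}
\|t\mathbf z\Psi\|^2+\|t\mathbf z^*\Psi\|^2
&\geq\sum_\pm\pm\big(\|t\Pi_\pm\mathbf z^*\Psi\|^2-\|t\Pi_\pm\mathbf z\Psi\|^2\big)+o(1)\\
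&=\int_q\phi_1^2\Tr|\mathsf N_\kappa|+o(1).
\end{align*}
By the same lemma, the left side equals, up to $o(1)$,
\[
\sum_\pm\Big(2\sum_j\|t\phi_1b_{\pm\kappa,j}\Psi\|^2-\lambda\|t\phi_1Y_{\pm\kappa}\Psi\|^2\Big)+\int_q\phi_1^2\Tr|\mathsf L_\kappa|.
\]
Sum over $\kappa$ and divide by $4$. By \eqref{det} and Lemma \ref{disc},
\begin{equation}\label{s4}
\sum_{\kappa,j}\|t\phi_1b_{\kappa j}\Psi\|^2-\frac\lambda2\sum_\kappa\|t\phi_1Y_\kappa\Psi\|^2\geq F(\beta)-C\delta+o(1).
\end{equation}

Combining \eqref{s1}--\eqref{s4}, we obtain
\[
V^{-1}\langle\Psi,\Hc\Psi\rangle\geq\big(1-\tfrac12C_*|\lambda|\big)\widetilde\E+F(\beta)-C\delta+o(1).
\]
We take $\lambda_0\leq2/C_*$ and let $\delta\to0$. This proves the lower bound in Theorem \ref{thm3}.

\subsection{Upper bound}
We now use Lemma \ref{disc} with the normalization \eqref{n2}. For $q\in U$ and each $\kappa$, take exact bosons $\mathsf b_j$ and $\mathsf b'_l$, labelled by the modes of $\kappa$ and $-\kappa$. Consider
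\[
\mathsf h=\sum_j\ell_{\kappa j}\mathsf b_j^*\mathsf b_j+\sum_l\ell_{-\kappa,l}\mathsf b_l'^*\mathsf b'_l-\frac{\lambda_q}2(\mathsf Y^*\mathsf Y+\mathsf Y\mathsf Y^*),
\]
where
\[
\mathsf Y=\sum_j(e_{\kappa j},1)\mathsf b_j+\sum_l(e_{-\kappa,l},1)\mathsf b_l'^*.
\]
This is a positive definite quadratic Hamiltonian with real coefficients. By Bogoliubov's diagonalization, its ground state energy is \eqref{det}, and its unique ground state is the vacuum transformed by $\exp(\sum\Theta^\kappa_{jl}\mathsf b_j^*\mathsf b_l'^*-{\rm h.c.})$. The real matrix $\Theta^\kappa$ is radial and smooth in $q$ on each closed annulus. Uniqueness gives $\Theta^{-\kappa}=(\Theta^\kappa)^T$.

Choose a radial $\chi\in C_c^\infty(U;[0,1])$ such that replacing $\Theta$ by $\chi\Theta$ changes $\int_q\langle\mathsf h\rangle$ by at most $\delta$. Cut off the $e_{\kappa j}$ as before, without changing them on the support of $\chi$. Define
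\[
K=\frac12\sum_{\kappa,j,l}\int_\Lambda(\chi\Theta^\kappa_{jl}b_{\kappa j})^*(x)\,b^*_{-\kappa,l}(x)\,dx-{\rm h.c.},\qquad\Psi_\theta=e^{\theta K}\Omega,
\]
for $0\leq\theta\leq1$. These states are physical.

The commutator $[\nu_x,b^*(A(y))]$ is $b^*(g_xA(y)+A(y)g_x)$. By Lemma \ref{loc}(a),(b),
\[
\|[\nu_x,K]\Phi\|_\F\leq C\int g(x-y)\,\|(\nu_y+1)\Phi\|_\F\,dy.
\]
The inequalities of Young and Gronwall yield
\begin{equation}\label{gron}
\sup_{0\leq\theta\leq1}\|(\nu+1)\Psi_\theta\|\leq C_\delta.
\end{equation}

For regular $f$, \eqref{comm} and \eqref{trace} give
\[
[b_{\kappa f},K]=b^*_{-\kappa,\mathsf Kf}+{\rm Err},\qquad\mathsf Kf=\sum_{j,l}\chi\,(f,e_{\kappa j})\,\Theta^\kappa_{jl}\,e_{-\kappa,l}.
\]
The error has two kinds of terms. The first are multipliers of size $o(1)$ applied to regular pair operators. The second are integrals over $y$ of an operator from Lemma \ref{loc}(c) times a regular $b^*(y)$. The order of these two factors is immaterial, since their commutator is a pair operator with weighted Hilbert--Schmidt norm $O(n^{-1}\varrho(x-y)^{-M})$. Thus Lemma \ref{loc} and \eqref{gron} give $\|{\rm Err}^\#\Psi_\theta\|=o(1)$.

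The map $\mathsf K$ acts on the coefficients of the $e_{\kappa j}$ by a smooth matrix. So the linear evolution stays in a compact family of regular modes, and Duhamel's formula gives
\[
e^{-\theta K}b_f\Psi_\theta=\big(b_{\cosh(\theta\mathsf K)f}+b^*_{\sinh(\theta\mathsf K)f}\big)\Omega+o(1),
\]
uniformly in $\theta$. The same holds for $b_f^*$, with the adjoint operator on the right. By \eqref{trace}, every inner product $\langle b_f^\#\Psi_\theta,b_{f'}^\#\Psi_\theta\rangle$ with regular modes converges to its value in the corresponding bosonic state.

Since $[\Hc_0,b_f^*]=b^*_{\ell f}$, the derivative $V^{-1}\partial_\theta\langle\Hc_0\rangle_{\Psi_\theta}$ is a finite sum of such inner products. Hence the kinetic energy also converges to its bosonic value.

For the interaction, Lemma \ref{diag} and \eqref{gron} give $D_\kappa\Psi_1=o(1)$. The state $\Psi_1$ has no excitations with small $|h|$. So $b_{\hw(1-u_\eta)}\Psi_1=0$ for small $\eta$, and \eqref{create} gives $\|b^*_{\hw(1-u_\eta)}\Psi_1\|^2\leq C\eta+o(1)$. Thus $\|X_\kappa\Psi_1\|^2$ converges to its bosonic value as well. In that value, the part of $\hw$ orthogonal to the $e_{\kappa j}$, and the momenta outside $U$, contribute $O(\delta)$. Altogether,
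\[
\limsup V^{-1}\langle\Psi_1,\Hc\Psi_1\rangle\leq\frac12\sum_\kappa\int_{q\in U}\inf\sigma(\mathsf h)+C\delta\leq F(\beta)+C\delta,
\]
with $C$ independent of $\delta$. This completes the proof of Theorem \ref{thm3}.\qed

\section{Proof of Theorems \ref{thm1} and \ref{thm2}}\label{sec:proof}
Put $\bar m_L=V^{-1}\Tr\mathsf P\sigma^3$, and let $P_L$ be the finite-volume version of $P$. Expanding the square in \eqref{model} gives
\begin{equation}\label{exact}
H-B_LS^3=V\Big(-P_L(\beta_k)+\frac{\lambda\bar m_L^2}{2n}\Big)+\Hc,\qquad B_L=\beta_k-\frac{\lambda\bar m_L}n.
\end{equation}
For $\beta_k=0$, Corollary \ref{apriori} implies
\begin{equation}\label{stab}
-P_L(0)-\tfrac12\big(P_L(2B)-P_L(0)\big)-C\leq e_L(B)\leq-P_L(0)+C
\end{equation}
for all $B$. At fixed $k$, Condition \ref{cond} gives $P_L(B)=o(B^2)$ as $B\to\infty$, uniformly in $L$. In particular $H_J$ is bounded below and has ground states.

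\begin{proof}[Proof of Theorem \ref{thm2}]
We may assume $\lambda\neq0$. As $F$ is continuous, it suffices to consider convergent sequences $B=B_k$. For bounded $y$,
\[
P(y)=P(0)+\frac n2y^2+\frac{n\mathcal D''(0)}{24k^2}y^4+O(nk^{-4}),
\]
and this expansion can be differentiated. Let $\beta_k$ solve $B=\beta_k-\lambda P'(\beta_k)/n$, so that $\beta_k=B/(1-\lambda)+O(k^{-2})$. As $L\to\infty$ we have $\bar m_L\to P'(\beta_k)$ and $e_L(B_L)\to e(B)$. By \eqref{exact} and Theorem \ref{thm3},
\[
e(B)=-P(\beta_k)+\frac n{2\lambda}(\beta_k-B)^2+F(\beta_k)+o(1).
\]
The sum of the first two terms is stationary in $\beta_k$. So we may replace $\beta_k$ by $B/(1-\lambda)$, at a cost $O(nk^{-4})$. Finally, $n=k/\pi$ for $d=2$, and $n=k^2/\pi^2$ for $d=3$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm1}]
The operator $|\bS|^2$ commutes with $H$ and has eigenvalues $M(M+2)$, with $M\in\mathbb N_0$. Let $\epsilon(M)$ be the lowest energy of $H$ in that sector. By rotation invariance, $Ve_L(B)=\min_M(\epsilon(M)-BM)$ for $B\geq0$. Moreover,
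\[
-\frac{J(M+1)^2}{2nV}=\min_{B\geq0}\Big(\frac{nVB^2}{2J}-B(M+1)\Big).
\]
Hence, if $M$ occurs in a ground state of $H_J$, then $B=J(M+1)/(nV)$ minimizes $e_L(B)+nB^2/(2J)-B/V$. By \eqref{stab}, these minimizers stay bounded as $L\to\infty$. Their limit points lie in the set $\mathcal M_J$ of minimizers of
\[
\mathcal G_J(B)=e(B)+\frac{nB^2}{2J},\qquad B\geq0.
\]
Comparing two values of $J$ shows that $m_L(J)$ is nondecreasing. It also shows that $\max\mathcal M_J\leq\min\mathcal M_{J'}$ if $J<J'$.

Put $W(B)=F(\beta)-F(0)-u_d\beta^4$, with $\beta=B/(1-\lambda)$. By Proposition \ref{prop}, $W(B)/B^2$ has a limit as $B\downarrow0$, and lies strictly below this limit for small $B>0$. So there are $0<B_2<B_3\leq\frac14$ such that
\begin{equation}\label{noncon}
W(B)>\frac{B^2}{B_3^2}\,W(B_3)\qquad\text{for }0<B\leq B_2.
\end{equation}
Fix $B_1\in(0,B_2)$. Let $B\in[B_1,B_2]$ and $r=B^2/B_3^2$. In the combination below, all terms proportional to $B^2$ cancel. So Theorem \ref{thm2} gives
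\[
\mathcal G_J(B)-(1-r)\mathcal G_J(0)-r\,\mathcal G_J(B_3)=W(B)-rW(B_3)+o(1),
\]
with an error independent of $J$. By \eqref{noncon}, the right side is positive for large $k$, uniformly in $B\in[B_1,B_2]$. Therefore
\begin{equation}\label{gap}
\mathcal M_J\cap[B_1,B_2]=\emptyset\qquad\text{for every }J>0.
\end{equation}

By \eqref{stab} and \eqref{count}, $e(B)\geq e(0)-C_2(nB^2+1)$ for all $B$, with $C_2$ independent of $k$. Thus $\mathcal M_J\subset[0,n^{-1/2}]$ for $J\leq J_0=1/(4C_2)$. For $J=2$ and large $k$, Theorem \ref{thm2} shows that $\mathcal G_J(B_3)<\mathcal G_J(B)$ for all $B\leq B_2$. Consequently
\[
J_*=\sup\{J:\mathcal M_J\cap[0,B_1)\neq\emptyset\}
\]
lies in $[J_0,2]$. By \eqref{gap} and monotonicity, $\mathcal M_J\subset[0,B_1)$ for $J<J_*$, and $\mathcal M_J\subset(B_2,\infty)$ for $J>J_*$.

Since $m_L$ is monotone, we may let $J$ approach $J_*$ from either side. We get $\limsup_Lm_L(J)\leq nB_1/J_0$ for $J<J_*$, and $\liminf_Lm_L(J)\geq nB_2/2$ for $J>J_*$. The theorem follows with $m_*=B_2/2$ and $B_1\leq\delta J_0$.
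\end{proof}

\appendix
\section{The singular term}\label{app}
We prove Proposition \ref{prop}, decreasing $\lambda_0$ if necessary. Put $\Delta=2\beta$. The term $\kappa=0$ in \eqref{defF} does not depend on $\beta$, and the terms $\kappa=\pm1$ are equal. Hence, up to a constant,
\[
F(\beta)=\frac1\pi\int_q\int_0^\infty\Phi(\Delta,\omega,q;\lambda_q)\,d\omega,\qquad\Phi=\log\big|1-\lambda'+\lambda'\omega G(\omega+i\Delta,q)\big|.
\]
Here $G(z,q)$ is the spherical average of $(z+iv\cdot q)^{-1}$, that is,
\[
G=(z^2+|q|^2)^{-1/2}\quad(d=2),\qquad G=|q|^{-1}\arctan(|q|/z)\quad(d=3).
\]
The function $\Phi$ is bounded, even in $\Delta$, and homogeneous of degree zero in $(\Delta,\omega,q)$.

Let $\rho=(\omega^2+|q|^2)^{1/2}$. The branch points $z=\pm i|q|$ lie at distance $\rho$ from $\omega$. So $\omega G(\omega+i\Delta,q)$ is analytic and uniformly bounded for complex $|\Delta|\leq c\rho$. For small $\lambda'$ it follows that
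\[
\Phi=\Phi_0+\Delta^2\Phi_2+\Delta^4\Phi_4+O(\Delta^6\rho^{-6}),\qquad|\Delta|\leq c\rho.
\]
The coefficient $\Phi_{2j}$ is homogeneous of degree $-2j$. It and its derivative in $\lambda'$ are $O(\rho^{-2j})$. The integral of $\Phi_2$ over $|q|\leq1$, $\omega>0$ converges, and defines $c_2$. The remainder $\mathcal R=\Phi-\Phi_0-\Delta^2\Phi_2$ satisfies
\[
|\mathcal R|\leq C\min(\Delta^2\rho^{-2},\Delta^4\rho^{-4}).
\]
With $a=\lambda/(1-\lambda)$, we have at $\lambda'=\lambda$
\begin{equation}\label{series}
\Phi=\log(1-\lambda)+\re\sum_{j\geq1}\frac{(-1)^{j+1}}ja^j(\omega G)^j.
\end{equation}
The bounds above hold for $(\omega G)^j$ with constants $C^j$. This justifies termwise integration below.

\subsection*{Two dimensions}
By scaling and dominated convergence,
\[
\iint\mathcal R\,dq\,d\omega=|\Delta|^3\Big(\iint\mathcal R(1,\omega,q;\lambda)\,dq\,d\omega+o(1)\Big).
\]
For $\re z>0$ we have $\int_{\R^2}\partial_zG^j\,dq=-2\pi z^{1-j}$, and so $\int_{\R^2}\partial_z^4G^j\,dq=2\pi(j^3-j)z^{-j-2}$. By Taylor's formula, $\re(\omega G)^j$ contributes
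\[
I_j=2\pi(j^3-j)\lim_{\eta\downarrow0}\int_0^1\frac{(1-y)^3}6\,\re\int_\eta^\infty\frac{\omega^j\,d\omega}{(\omega+iy)^{j+2}}\,dy.
\]
The inner integral equals $\frac1{(j+1)\eta}\sum_{l=1}^{j+1}(1+iy/\eta)^{-l}$. Furthermore, $\int_0^\infty\re(1+iy)^{-l}dy$ is $\pi/2$ for $l=1$, and zero for $l\geq2$. Hence $I_j=\pi^2j(j-1)/6$. The coefficient of $|\Delta|^3$ in $F$ is therefore
\[
\frac1{24\pi}\sum_{j\geq1}(-1)^{j+1}(j-1)a^j=-\frac1{24\pi}\frac{a^2}{(1+a)^2}=-\frac{\lambda^2}{24\pi}.
\]

\subsection*{Three dimensions}
The regions $\rho\leq|\Delta|/c$ and $\rho\geq1$ contribute $O(\Delta^4)$ to $\iint\mathcal R$. In between, we may replace $\mathcal R$ by $\Delta^4\Phi_4$ and $\lambda_q$ by $\lambda$, at the same cost. By homogeneity,
\[
\iint\mathcal R\,dq\,d\omega=\Delta^4\log\frac1{|\Delta|}\int_{\R^3}\frac1{24}\,\partial_z^4\log\big(1+aG(z,q)\big)\Big|_{z=1}dq+O(\Delta^4).
\]
The term $j=1$ of \eqref{series} vanishes here, because $\int_{\R^3}\partial_z^2G\,dq=2\pi^2$ is constant. For $j=2$, uniformly for complex $z$ near $1$,
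\[
\int_{|q|<R}G^2dq=4\pi z\int_0^{R/z}\arctan^2y\,dy=\pi^3R-4\pi^2z\log\frac Rz+c'z+O(R^{-1}).
\]
Thus $\int_{\R^3}\partial_z^4G^2\,dq=8\pi^2$ at $z=1$. The coefficient of $\Delta^4\log(1/|\Delta|)$ in $F$ is therefore
\[
\frac1{8\pi^4}\Big(-\frac{\pi^2a^2}6+O(a^3)\Big)=-\frac{\lambda^2}{48\pi^2}\big(1+O(\lambda)\big).
\]
Substituting $\Delta=2\beta$ completes the proof.\qed

\end{document}
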